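# Flat cones are not tangent flows of four-dimensional Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no finite-time singularity of a closed four-dimensional Ricci flow has a flat cone $\mathbb R^4/\Gamma$ as a tangent flow. Every singularity is therefore modeled on a non-flat shrinking soliton, and the scalar curvature blows up at least at the Type I rate. Singular round orbifolds are also excluded. Both results follow from a local theorem with no uniform curvature hypothesis: whenever Ricci flows converge to an orbifold flow, each singular point is resolved by a Ricci-flat ALE bubble, whose size obeys a differential law. We also show that ancient flows with tangent flow $\mathbb R^4/\Gamma$ are automatically ALE, which removes the decay hypothesis from the classification of Lopez and Ozuch.

## 1. Introduction

By Bamler's theory [B3], the tangent flows of a closed four-dimensional Ricci flow at a singular time are shrinking solitons on orbifolds with isolated singularities. The theory leaves open a degenerate possibility: the soliton could be a flat cone $\mathbb R^4/\Gamma$, which does not move at all. How such orbifold singularities form is the question that motivates the work of Lopez and Ozuch [LO].

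**Previous results.**

- Tangent flows are smooth and non-flat at Type I singularities [EMT]. See [BD] for a local Type I theory. Singularities on compact Kähler surfaces are now known to be of Type I [CCHZ, XZ].
- If the scalar curvature is bounded, every tangent flow is a flat cone; see [BZ, Si]. OpenAI [O1] recently proved that such flows do not become singular. This gives $\limsup_{t\to T}\max R=\infty$ at a singular time $T$, with no rate. It does not exclude flat tangent flows when $R$ is unbounded.
- Deruelle and Ozuch [DO2] constructed flows that bubble off hyperkähler ALE spaces. They asked whether singular spherical and cylindrical orbifolds can be excluded as finite-time singularity models. They also asked whether orbifold limits always bubble off Ricci-flat ALE spaces.
- Lopez and Ozuch [LO] classified ancient spin flows with group in $SU(2)$ that are ALE of order $>4/3$. They asked whether decay of order $>1$ is automatic.

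All flows below are four-dimensional. Unless they are given only locally, they are complete and have bounded curvature on compact time intervals. The group $\Gamma\subset O(4)$ is finite and nontrivial, and acts freely on $S^3$. Shrinkers are normalized by $\operatorname{Ric}+\nabla^2f=\frac12g$, and $W$ is the Weyl tensor.

**Theorem A.** *Let $(M^4,g_t)_{t\in[0,T)}$ be a closed Ricci flow that becomes singular at $T<\infty$. No tangent flow at time $T$ is a flat cone $\mathbb R^4/\Gamma$. Thus every tangent flow at a singular point has positive scalar curvature, and*
$$\liminf_{t\to T}\,(T-t)\max_M R(\cdot,t)>0 .$$

Hallgren [Hal] showed that all tangent flows are Ricci-flat cones if the Ricci curvature is bounded below and the volume stays away from zero. By Theorem A, closed four-dimensional flows with these two bounds extend smoothly.

**Theorem B.** *In the same situation, no tangent flow is a round orbifold $S^4/G$ with singular points. If the tangent flow at a point is unique, then each of its orbifold points $p$, with group $\Gamma$, satisfies*
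$$R(p)+C_\Gamma|W|(p)\ge3,$$
*where $C_\Gamma$ depends only on $\Gamma$. In particular, a unique tangent flow cannot be a singular quotient of $S^3\times\mathbb R$.*

We do not decide the case of singular quotients of $S^2\times\mathbb R^2$.

**Theorem C.** *Let $(M^4,g_t)_{t\le0}$ be an ancient flow with bounded Nash entropy, one of whose tangent flows at infinity is $\mathbb R^4/\Gamma$. Then every $g_t$ is ALE of every order $\beta<2$. As $t\to-\infty$, suitable rescalings of $g_t$ subconverge to non-flat Ricci-flat ALE orbifolds. If $\Gamma\subset SU(2)$ and $M$ has a spin structure compatible with its end, as in [LO], then the flow is static and hyperkähler.*

These theorems follow from a local result. Let $g_o(t)$, for $t$ in an open interval $I$, be a smooth orbifold Ricci flow on $B^4/\Gamma$ with singular point $p$. Let $(M_i,g_i(t))_{t\in I}$ be Ricci flows. Assume that $g_i\to g_o$ locally smoothly, under time-independent embeddings of an exhaustion of $(B^4/\Gamma)\setminus\{p\}$. Nothing is assumed about the part of $M_i$ that replaces $p$.

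Small spheres about $p$ give constant mean curvature hypersurfaces in $M_i$. Continue them inward as long as they stay almost round, and let $\varepsilon_i(t)$ be the radius at which this stops (§3). For a Ricci-flat ALE orbifold $Y$, let $V(Y)\ge0$ be its volume deficit relative to its asymptotic cone (§4).

**Theorem D.**

**(a)** *On each compact $J\subset I$, the ratio $\sup_J\varepsilon_i/\inf_J\varepsilon_i$ stays bounded as $i\to\infty$.*

**(b)** *If $t_i\to t\in I$, the flows rescaled by $\varepsilon_i(t_i)^{-2}$ about $t_i$ subconverge to a static, non-flat, Ricci-flat ALE orbifold $Y$ with group $\Gamma$. The spheres bound compact regions, which subconverge to a finite tree of such orbifolds with root $Y$.*

**(c)** *Suppose also that $t_i'\to t'\in I$ with $t'\ge t$, and that $\varepsilon_i(t_i)^{-2}g_i(t_i')$ converges to $Y'$. Then*
$$\left|\log\frac{V(Y')}{V(Y)}+\frac23\int_t^{t'}R_o(p,s)\,ds\right|\le\frac23\,C_\Gamma\int_t^{t'}|W_o|(p,s)\,ds .$$

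Part (b) answers the bubbling question of [DO2]. For orbifolds of nonzero constant curvature, (c) gives $\varepsilon^2\sim|t|^{2/3}$, which is the rate of the examples in [DO2].

**Method and credit.** We use Bamler's theory and the static tree inequality of the preprint [O2]. Both are stated in §2, and the tree inequality is applied once, in §6.

Several ideas below are used in [O1] under a scalar curvature bound:

- removing the slowest mode on a neck by the Bianchi identity;
- attaching an ALE end at a fixed multiple of the bubble scale;
- comparing the Einstein–Hilbert functional with the Ricci energy;
- selecting times by a maximal function.

Without that bound, one does not know in advance that the bubbles are Ricci-flat, or that their scale varies slowly, or even that the neck bounds a small region. We obtain these facts from a Liouville theorem for necks (§4), point selection (§7), and induction on $|\Gamma|$. We also absorb the negative term $-\int R^2$ in the energy identity, and we compute the effect of a curved background (§6).

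## 2. Quoted results

### Limits of Ricci flows

We use the following facts from [B1, B2] and [B3, §2]. The appendix of [B4] covers complete flows.

**(B1)** Pointed flows with a lower volume bound at the base point subconverge in the $\mathbb F$-sense. The convergence is smooth on the regular part, which contains the smooth limit around the base point when there is one. Tangent flows at a singular time, or at infinity when the Nash entropy is bounded, are complete orbifold shrinkers with isolated singularities. Each has $R>0$ or is a finite quotient of $\mathbb R^4$. The tangent flow $\mathbb R^4$ does not occur at a singular point. All tangent flows at a given point, or at infinity, have the same entropy.

**(B2)** Let $\nu$ be the conjugate heat kernel measure of the base point. If $R\ge-o(1)$ and $\iint|\operatorname{Ric}|^2\,d\nu_t\,dt\to0$ on compact time intervals, then the limit is a static complete Ricci-flat orbifold with isolated singularities [B3, Theorems 2.16 and 2.46].

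**(B3)** On a limit flow, the pointed Nash entropy $\mathcal N_x(\tau)$ is nonincreasing. As $\tau\to0$ it tends to the entropy of the tangent flows at $x$, which is $-\log|\Gamma|$ for $\mathbb R^4/\Gamma$. Its limit as $\tau\to\infty$ is independent of $x$. If it is constant, the flow before $x$ is self-similar about $x$.

### The tree inequality

Write $g_e$ for the Euclidean metric. For an ALE metric of order $>1$, put
$$E(g)=\lim_{\rho\to\infty}\Big(\int_{r<\rho}R\,dV-\int_{r=\rho}(\partial_jg_{ij}-\partial_ig_{jj})n_i\,dS\Big).$$
This is independent of the ALE chart and scales like length squared. Its first variation is $\int\langle\frac12Rg-\operatorname{Ric},\dot g\rangle$; see [DO1, O2]. If $x$ is the Euclidean radial field and $\zeta$ is a cutoff equal to $1$ near infinity, scaling gives
$$2E(g)=\int\big\langle\tfrac12Rg-\operatorname{Ric},\,2g-\mathcal L_{\zeta x}g\big\rangle.\tag{2.1}$$

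Fix a finite rooted tree of Ricci-flat ALE four-orbifolds $Y_v$. The children of $v$ correspond to the singular points of $Y_v$, with matching groups. Smooth metrics $g_i$ *converge to the tree* if there are scales $s_v=s_{v,i}$, with $s_c/s_v\to0$ for each child $c$ of $v$, such that the following hold.

- The metrics $s_v^{-2}g_i$ converge on compact subsets ("cores") of the regular part of $Y_v$.
- The cores are joined by annuli $\{Cs_c\le r\le s_v/C\}/\Gamma_c$. On these, $|g_i-g_e|\lesssim w_c:=(s_c/r)^\alpha+(r/s_v)^\alpha$ with $20$ scaled derivatives, for some $\alpha>0$.

**Tree inequality** [O2, Theorem 2.2]. *Let $g_i$ converge to a fixed tree, with $s_{\rm root}=1$. Suppose that $|g_i-g_e|\lesssim r^{-\beta}$ on the root end, with $20$ scaled derivatives, where $\beta>1$. Suppose that $M_i\to0$ and that, with $10$ scaled derivatives,*

- *$s_v^2|\operatorname{Ric}|\lesssim M_i$ on the cores,*
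- *$r^2|\operatorname{Ric}|\lesssim M_iw_c$ on the joining annuli,*
- *$r^2|\operatorname{Ric}|\lesssim M_ir^{-\beta}$ on the root end.*

*Then $E(g_i)=o(M_i)$.*

## 3. Necks

Fix $\eta\in(0,\frac1{100}]$, and then a small $\delta=\delta(\Gamma,\eta)$.

A *$\delta$-sphere of radius $r$* is a hypersurface of constant mean curvature $3/r$ that is the image of the unit sphere under an embedding of $\{\frac1{10}<|x|<10\}/\Gamma$ with $\|r^{-2}g-g_e\|_{C^{100}}<\delta$.

Since $\Gamma$ fixes no nonzero vector, the Jacobi operator $\Delta+3$ of $S^3/\Gamma$ is invertible. A $\delta$-sphere in a flow therefore lies in a locally unique smooth family $\Sigma_{r,t}$, which is a foliation for fixed $t$. A *neck* over a set of pairs $(r,t)$ is such a family of $\delta$-spheres.

On a neck, $r$ is a function, and
$$|\operatorname{Rm}|\lesssim\delta r^{-2},\qquad|\partial_tr|\lesssim\delta/r .$$
A parabolic box of bounded size relative to $r$ has a time-independent chart in which $g$ is close to $g_e$ and $r$ is close to $|x|$. We take $\delta$ so small that our estimates also hold for necks of $C\delta$-spheres, which arise from limits and from §5.

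Pointwise estimates on necks include the scaled derivatives $r^j\nabla^j$ up to a fixed high order. Only a bounded number of derivatives is lost in the paper, and metrics of finite regularity can be mollified.

In the setting of Theorem D, fix a compact $J\subset I$. For small $r_0$ and large $i$ there are $\delta$-spheres $\Sigma_{r_0,t}$ for $t\in J$. Define $\varepsilon_i(t)$ as the infimum of the radii down to which this family continues through $\delta$-spheres. Then $\sup_J\varepsilon_i\to0$. Also $\inf_J\varepsilon_i>0$ for each $i$, because a $\delta$-sphere of radius $r$ carries a loop of length $\lesssim r$ whose holonomy is far from the identity.

**Lemma 3.1** (compare [BKN]). *Suppose that a time slice of a neck satisfies $r^2|\operatorname{Rm}|\lesssim\omega(r)$, where $\omega\lesssim\delta$ and $|r\omega'|\le4\omega$. Then it has a chart in $\mathbb R^4/\Gamma$ in which $g-g_e$ and $|x|/r-1$ are $O(\omega)$.*

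*Proof.* Rescale a dyadic annulus to unit size and pass to its universal cover. Parallel transport and a partition of unity give an orthonormal coframe with covariant derivative $O(\omega)$. Integrating it gives coordinates with $g-g_e=O(\omega)$.

In these coordinates the deck transformations are $O(\omega)$-close to a Euclidean action conjugate to $\Gamma$. Averaging makes the coordinates equivariant. Consecutive charts differ by an isometry of $\mathbb R^4/\Gamma$, up to $O(\omega)$. Compose with this isometry and interpolate. The estimate for $r$ follows from the invertibility of the Jacobi operator. ∎

### A weighted estimate

Let $\Box=\partial_t-\Delta$. We consider three types of tensor $T$, each with a first-order operator $\mathcal B$:

1. algebraic curvature tensors, with $\mathcal BT=d^\nabla T$;
2. symmetric two-tensors, with $\mathcal BT=\operatorname{div}T-\frac12d\operatorname{tr}T$;
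3. one-forms with values in symmetric two-tensors, with $\mathcal BT=\big(d^\nabla T,\ \nabla(T_{iij}-\frac12T_{jii})\big)$.

For $T=\operatorname{Rm}$ or $\operatorname{Ric}$, we have $\mathcal BT=0$ and $\Box T=\operatorname{Rm}*T$. For $T=\nabla\operatorname{Ric}$, we have $\mathcal BT=\operatorname{Rm}*\operatorname{Ric}$ and $\Box T=\operatorname{Rm}*T+\nabla\operatorname{Rm}*\operatorname{Ric}$.

**Lemma 3.2.** *Let $\Phi(r)>0$ satisfy $\eta/2\le r\Phi'/\Phi\le4-\eta/2$. Let $T$ be a tensor on a neck that vanishes near the radial boundaries and at the initial time. Then*
$$\iint\Phi^2\big(|T|^2+|r\nabla T|^2\big)r^{-4}\lesssim\iint\Phi^2\big(|r^2\Box T|^2+|r\mathcal BT|^2\big)r^{-4}.$$
*The same holds on a single time slice, with $\Delta$ in place of $\Box$.*

*Proof.* First let the neck be flat. On the cover, expand the Cartesian components of $T$ in spherical harmonics:
$$T=\alpha_0(r,t)+\alpha_1(r,t)[x]+T_2 .$$
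Here $\alpha_1[x]$ is linear in $x$, and $T_2$ has degrees $\ge2$. Each term is equivariant.

With $\psi=\Phi/r$, integration by parts gives
$$\iint|\nabla(\psi T_2)|^2-|\nabla\psi|^2|T_2|^2\le\iint\psi^2\langle\Box T,T_2\rangle .$$
In degrees $\ge2$, Hardy's inequality has constant $1+8=9$. On the other hand, $|r\psi'/\psi|\le3-\eta/2$. This proves the estimate for $T_2$.

Let $\sigma$ be the symbol of $\mathcal B$. We need two algebraic facts.

*(i) If $\sigma(x)\alpha=0$ for all $x$, then $\alpha=0$.* This is immediate for all three types.

*(ii) If $\alpha[x]$ is linear and equivariant, and $\sigma(x)\alpha[x]=|x|^2c$ with $c$ constant, then $\alpha=0$.*

For type 2, the vector $c$ is invariant, hence zero. The coefficients $G_{ijk}$ of $\alpha-\frac12(\operatorname{tr}\alpha)g_e$ are then symmetric in $i,j$ and antisymmetric in $j,k$. So they vanish.

For types 1 and 3, wedging $x\wedge\alpha[x]=|x|^2c$ with $x$ shows that $c=0$. Hence $\alpha[x]=x\wedge S$ with $S$ constant. For type 3, the second component of $\mathcal B$ then gives $Sx=\frac12(\operatorname{tr}S)x$, so $S=0$. For type 1, pair symmetry gives
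$$x_iS_{jkl}-x_jS_{ikl}=x_kS_{lij}-x_lS_{kij}.$$
Taking $x=e_i$ with $i\notin\{j,k,l\}$ shows that $S=0$.

Now take the components of $\mathcal BT-\mathcal BT_2$ of degrees $1$ and $2$. By (i) and (ii),
$$|\partial_r\alpha_0|+r|\partial_r\alpha_1|\lesssim\|\mathcal BT\|_{L^2(S^3)}+\|\nabla T_2\|_{L^2(S^3)} .$$
Since $r\Phi'/\Phi\ge\eta/2$, the one-dimensional Hardy inequality bounds $\alpha_0$ and $r\alpha_1$. This proves the flat estimate. Interior estimates add $r^2\nabla^2T$ to its left side.

On a general neck, choose a partition of unity $\sum\theta_j^2=1$ in $(\log r,t)$ with bounded overlap and with $r|\nabla\theta_j|+r^2|\Box\theta_j|$ small. Its supports are boxes of a fixed large size. For small $\delta$, the flat estimate applies to each $\theta_jT$ by perturbation. Sum over $j$ and absorb the commutators. The proof on a single time slice is the same. ∎

### Decay on necks

Consider a neck over $[a/2,\ell]\times I'$, where $|I'|\lesssim\ell^2$. Our time cutoffs $\chi$ vanish at the initial time. They are hundredth powers of functions with values in $[0,1]$ and Lipschitz constant $\lesssim\ell^{-2}$. Thus, for $r\le\ell$, $\sigma>0$ and $|t'-t|\lesssim r^2$,
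$$r^2|\chi'|\le\sigma\chi+C_\sigma(r/\ell)^{200},\qquad\chi(t')\lesssim\chi(t)+(r/\ell)^{200}.\tag{3.1}$$
Put $A_\rho=\{\rho/2\le r\le2\rho\}$, and define
$$\|T\|_\rho^2=\ell^{-2}\int_{I'}\frac{\chi^2}{|A_\rho|}\int_{A_\rho}|T|^2,\qquad D(\ell)^2=\ell^{-2}\int_{I'}\int_{a/2\le r\le\ell}(r/\ell)^8|T|^2r^{-4}.$$

Let $T$ be $\operatorname{Rm}$ or $\operatorname{Ric}$. Apply Lemma 3.2 to $\chi T$, cut off at $r\sim a$ and $r\sim\ell$, with the weight
$$\Phi=\min\{(r/\rho)^{4-\eta/2},(r/\rho)^{\eta/2}\}.\tag{3.2}$$
The term $\operatorname{Rm}*T$ is absorbed. The cutoff terms are controlled by (3.1) and interior estimates. For $a\le\rho\le\ell/4$ we obtain
$$\|T\|_\rho\lesssim(a/\rho)^{4-\eta/2}\|T\|_a+(\ell/\rho)^{\eta/2}D(\ell).\tag{3.3}$$

Now consider a neck over $[a/2,b]\times[t_0-b^2,t_0]$, and take $I'=[t_0-\ell^2,t_0]$. Let $m^2$ bound the mean of $|T|^2$ over $A_a\times I'$ for all $\ell\in[a,b]$. Summing (3.3) over dyadic $\rho$ gives, for $\lambda\ge4$,
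$$D(\ell/\lambda)\le C\lambda\big(m(\lambda a/\ell)^{4-\eta/2}+\lambda^{\eta/2}D(\ell)\big).$$
Choose $\lambda$ with $C\le\lambda^{\eta/2}$, iterate, and apply interior estimates. At time $t_0$, for $2a\le r\le b/4$, this gives
$$|T|\lesssim m(a/r)^{4-\eta}+D(b)(b/r)^{1+\eta}.\tag{3.4}$$
In particular,
$$r^2|\operatorname{Rm}|\lesssim\delta\big((a/r)^{2-\eta}+(r/b)^{1-\eta}\big).\tag{3.5}$$

Finally, consider a single metric with a neck over $[a,\infty)$. Lemma 3.2 with the weight (3.2), applied to $\Delta\operatorname{Rm}=\operatorname{Rm}*\operatorname{Rm}+\nabla^2\operatorname{Ric}$, shows that
$$r^2|\operatorname{Ric}|\lesssim\delta(a/r)^{3/2}\quad\Longrightarrow\quad r^2|\operatorname{Rm}|\lesssim\delta(a/r)^{3/2}.\tag{3.6}$$

## 4. Bubbles are Ricci-flat

The following Liouville theorem uses no information about the region inside the neck.

**Proposition 4.1.** *There is $\kappa>2$ with the following property. If a Ricci flow is a neck over $\{r\ge C(1+|t|)^{1/\kappa},\ t\in\mathbb R\}$ and has $R\ge0$, then it is Ricci-flat.*

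*Proof.* First consider a neck over $[\frac12,\ell^4]\times[-2\ell^8,2\ell^8]$ with $R\ge0$, where $\ell$ is large. Let $\chi$ be supported in $|t|\le\ell^2$ and equal to $1$ for $|t|\le\ell^2/2$. Put $L=\ell^{2/3}$ and $\mu=\|\operatorname{Ric}\|_4$, where the subscript is the radius.

By (3.5), $D(\ell)\lesssim\ell^{-4+\eta}$. So (3.3) gives
$$\|\operatorname{Ric}\|_L\lesssim\mu L^{-4+\eta}+\ell^{-4+2\eta}.$$

The function $f=(r^\eta-1)_+$ satisfies $(\partial_t+\Delta-R)f\ge c\,r^{\eta-2}1_{r>1}$ in the sense of distributions. Let $\psi=\chi^2f$, cut off on $A_L$. Testing $\Box R=2|\operatorname{Ric}|^2$ against $\psi$ gives
$$2\iint|\operatorname{Ric}|^2\psi=-\iint R\,(\partial_t+\Delta-R)\psi .$$
Since $R\ge0$, this and (3.1) yield
$$\mu^2\lesssim L^{2+\eta}\|\operatorname{Ric}\|_L+\ell^{-10}.$$
Combining the two estimates, we get $\mu^2\lesssim\ell^{-8/3+3\eta}$. Thus $\int\chi^2\int_{A_4}|\operatorname{Ric}|^2\lesssim\ell^{-1/2}$. By interior estimates, $R\lesssim\ell^{-1/4}$ on $\Sigma_{4,1}$.

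Apply this to the given flow in units of a large length $a$, with $\ell=c\,a^{(\kappa-2)/8}$. We find that $R\lesssim a^{-(\kappa-2)/32}$ on $\Sigma_{4a,a^2}$.

Suppose that $R>0$ somewhere. Then $R>0$ at all later times. The weak Harnack inequality along a dyadic chain of boxes gives $R\ge c\,a^{-C_0}$ on $\Sigma_{4a,a^2}$, with $C_0$ independent of the flow. For $\kappa>32C_0+2$ this is a contradiction. Hence $R\equiv0$, and so $\operatorname{Ric}\equiv0$. ∎

If $\Sigma_r$ bounds a compact region $\Omega_r$, define
$$V_r=\tfrac r3|\Sigma_r|-|\Omega_r|-\tfrac1{12}|S^3/\Gamma|\,r^4 .$$
The next lemma is essentially due to Biquard and Hein [BH], whose renormalized volume is $-V$. We include a proof because we need uniform constants.

**Lemma 4.2.** *Let $(Y,\gamma)$ be a Ricci-flat ALE orbifold whose end is a neck over $[1,\infty)$. Then $V_r=V(Y)+O(r^{-4})$ for a constant $V(Y)$. There is a function $u$ with $\Delta u=8$ such that, for $r\ge4$,*
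$$u=r^2+O(r^{-2}),\qquad\mathbf o:=\nabla^2u-2\gamma=O(r^{-4}).$$
*Moreover $\int_Y|\mathbf o|^2=48\,V(Y)\lesssim1$. The constants do not depend on $Y$.*

*Proof.* The refined Kato inequality [GL] gives $\Delta|W^\pm|^{1/3}\ge-C|W|\,|W^\pm|^{1/3}$. By (3.6), the function $2r^{-2}-r^{-3}$, in ALE coordinates, is a barrier. Hence $|\operatorname{Rm}|\lesssim r^{-6}$, and Lemma 3.1 gives a chart of order $4$.

The trace-free second fundamental form of $\Sigma_r$ is therefore $O(r^{-5})$. The lapse $n=|\nabla r|^{-1}$ solves $(\Delta_\Sigma+|\mathrm{II}|^2)n=3r^{-2}$, so $n=1+O(r^{-8})$. It follows that
$$\Delta r^2=8+O(r^{-8}),\qquad|\Sigma_r|=|S^3/\Gamma|\,r^3\big(1+O(r^{-8})\big),\qquad\partial_rV_r=O(r^{-5}).$$

The Green function of $Y$ is $\lesssim d^{-2}$. So we can solve $\Delta u=8$ with $u=r^2+br^{-2}+o(r^{-2})$. Integrating this equation gives $b\,|S^3/\Gamma|=4V$. Integrating $\Delta(|\nabla u|^2-4u)=2|\mathbf o|^2$ gives $\int|\mathbf o|^2=12\,b\,|S^3/\Gamma|=48V$.

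Since $V\ge0$ and $|\Omega_2|\ge0$, the definition of $V_2$ bounds both quantities. The Green function estimate for $u-r^2$ is therefore uniform. ∎

**Lemma 4.3.** *Let $g_i$ be Ricci flows on intervals exhausting $\mathbb R$. Suppose they contain necks over sets exhausting $\{r\ge C(1+|t|)^{1/\kappa}\}$, and let $\varepsilon_i(t)$ be the radius down to which these necks continue.*

*Then a subsequence converges, smoothly on $Y_{\rm reg}\times\mathbb R$, to a static Ricci-flat ALE orbifold $Y$ with group $\Gamma$. For every bounded sequence $t_i$,*
$$c_1\limsup\varepsilon_i(t_i)^4\le V(Y)\le C_1\liminf\varepsilon_i(t_i)^4,\tag{4.1}$$
*where $c_1,C_1>0$ depend only on $\Gamma$ and $\delta$.*

*Proof.* The maximum principle gives $R\ge-o(1)$. So the limit neck is Ricci-flat, by Proposition 4.1. For a base point $(x,t)$ in the neck and any $s<t$,
$$2\int_s^t\!\!\int|\operatorname{Ric}|^2\,d\nu\,dt=R(x,t)-\int R\,d\nu_s\to0 .$$
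By (B1) and (B2), the limit is a static Ricci-flat orbifold $Y$ containing the limit neck. A diagonal argument lets $t\to\infty$. By the splitting theorem, the neck is the only end of $Y$.

The upper bound in (4.1) is Lemma 4.2 after scaling.

Suppose that no $c_1$ exists. After rescaling and shifting time, there are sequences with $\varepsilon_i(0)\to1$ whose limits $Y_j$ have $V(Y_j)\to0$. Apply the first part of the proof to a diagonal sequence. By Lemma 4.2, the end of the new limit carries a function with $\nabla^2u=2\gamma$. That end is a Ricci-flat cone, hence flat. By analyticity, the limit is $\mathbb R^4/\Gamma$. Smooth convergence then forces $\varepsilon_i(0)\to0$ along the diagonal sequence, a contradiction. ∎

We fix $\Lambda=2(C_1/c_1)^{1/4}$, and may assume $\Lambda\ge2$.

## 5. Attaching an ALE end

We need to replace the outer part of a neck by an ALE end, with an error proportional to the Ricci curvature. A plain cutoff would not achieve this. Write $\mathcal S\xi$ for the symmetrized gradient of $\xi$. At the flat metric, the linearized Ricci tensor is
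$$\operatorname{Ric}'(h)=-\tfrac12\Delta h+\mathcal S\mathcal Bh .$$

**Lemma 5.1.** *Let $b\ge100a$, $N=b^{-2}$ and $w=(a/r)^{1/4}+(r/b)^{1/4}$. Suppose that a neck over $[a/10,b]$ has a chart in which*
$$|g-g_e|\lesssim\delta w,\qquad r|\nabla\operatorname{Ric}|\lesssim\delta Nw .$$
*Then there is an ALE end $\tilde g$, equal to $g$ for $r\le a/2$, with the following properties.*

1. *On $r\le b/2$, the difference $h=\tilde g-g$ satisfies $|h|\lesssim Nr^2$ and $r|\partial^3h|\lesssim Nw$.*
2. *On the whole end, $|\operatorname{Ric}(\tilde g)|\lesssim N(a/r)^{7/2}$. In a suitable chart, $|\tilde g-g_e|\lesssim\delta(a/r)^{3/2}$.*

*Proof.* Scale so that $b=1$, and let $r$ denote $|x|$. Let $\theta$ be a cutoff equal to $1$ for $r\le0.6$ and to $0$ for $r\ge0.9$. Put $\zeta=1-\theta(\cdot/a)$ and $g^c=g_e+\theta(g-g_e)$. Since $\int_a^1w\,dr/r\lesssim1$, we have $|\operatorname{Ric}(g^c)|\lesssim\delta$ and $r|\partial\operatorname{Ric}(g^c)|\lesssim\delta w$.

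Consider symmetric tensors $F$ on $\mathbb R^4/\Gamma$ that vanish for $r\le a/2$. Give them the norm
$$\|F\|=\sup_{r\le2}\big(|F|+w^{-1}r|\partial F|\big)+\sup_{r\ge1}r^{7/2}|F|,$$
understood with scaled Hölder norms of high order.

Let $U=-2\Delta^{-1}F$ be the decaying potential. Singular integrals are bounded on Hölder spaces with weights $r^{-5/4}$ and $r^{-3/4}$. Applying this to $\partial F$ gives $|\partial^3U|\lesssim\|F\|w/r$ for $a/4\le r\le2$. For smaller $r$, where $U$ is harmonic, $|\partial^3U|\lesssim\|F\|/a$. Hence $|\partial^2U|\lesssim\|F\|$. Also $|U|\lesssim\|F\|r^{-3/2}$ for $r\ge1$.

The affine Taylor polynomial of $U$ at $0$ equals $\mathcal SZ$ for an equivariant vector field $Z$ of degree $\le2$, depending linearly on $F$. Set
$$h_F=U-\mathcal S(\theta Z),\qquad\xi_F=-\mathcal BU .$$
Equivariance gives $\xi_F(0)=0$. So for $r\le1$ we have $|h_F|\lesssim\|F\|r^2$ and $|\xi_F|\lesssim\|F\|r$. At the flat metric, $\operatorname{Ric}'(h_F)+\mathcal S\xi_F=F$.

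With $\gamma=g^c+h_F$, consider the map
$$F\mapsto\zeta\big(F-\operatorname{Ric}(\gamma)-\mathcal S_\gamma\xi_F\big).$$
It equals $-\zeta\operatorname{Ric}(g^c)$ plus a remainder. The remainder is $O\big((\delta w+\|F\|r^2)\|F\|\big)$ for $r\le1$, and $O(\|F\|^2r^{-5})$ for $r\ge1$. The corresponding difference estimates hold too. So the map is a contraction on a ball of radius $C\delta$.

At its fixed point, $\operatorname{Ric}(\gamma)=-\mathcal S_\gamma\xi$ for $r\ge a$. The Bianchi identity gives $\Delta_\gamma\xi+\operatorname{Ric}(\xi)=0$ there. We already know that $\xi=O(r^{-5/2})$ at infinity, and that $|\xi|\lesssim\delta a$ for $r\sim a$. The weight $r^{-5/2}$ is not indicial for the Laplacian on $\mathbb R^4\setminus\{0\}$. The weighted Schauder estimate, applied to $\xi$ cut off at $r\sim a$, therefore gives $|\xi|\lesssim\delta a(a/r)^{5/2}$.

Put $\tilde g=g^c+\zeta h_F$. Property 1 holds, and $|\operatorname{Ric}(\tilde g)|\lesssim\delta(a/r)^{7/2}$. The chart in property 2 comes from (3.6) and Lemma 3.1. ∎

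The value of $E$ depends on the choice of end only to second order.

**Lemma 5.2.** *Let two ALE metrics $g_0,g_1$ agree on a compact region bounded by $\Sigma_{a/4}$. Suppose that both satisfy property 2 of Lemma 5.1 for $r\ge a/10$. Then $|E(g_1)-E(g_0)|\lesssim a^6N^2$.*

*Proof.* Compose one chart with an isometry and interpolate on the common annulus. After scaling so that $a\sim1$, we may assume that the charts and the metrics agree for $|x|\le1$.

We use two equivariant weighted Hölder spaces, whose elements vanish on the unit ball $B_1$. The space $\mathcal H$ consists of symmetric tensors that are $O(r^{-3/2})$. The space $\mathcal V$ consists of vector fields $Ax+O(r^{-1/2})$ with $A$ skew.

For $v\in\mathcal H$ we have $v=v_1+\mathcal SZ_0$, where
$$v_1=-2\Delta^{-1}\operatorname{Ric}'(v),\qquad Z_0=2\Delta^{-1}\mathcal Bv .$$
On $B_1$, $\mathcal SZ_0=-v_1$. Let $A$ be the skew part of $\partial Z_0(0)$. Since $\partial^2Z_0$ is a linear combination of first derivatives of $\mathcal SZ_0$, the restriction of $Z_0-Ax$ to $B_1$ has norm $\lesssim\|v_1\|$. Subtract from $Z_0-Ax$ a bounded linear, compactly supported extension of this restriction. This defines a bounded operator $L:\mathcal H\to\mathcal V$ with
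$$L\mathcal S=\mathrm{id},\qquad\|v-\mathcal SLv\|\lesssim\|\operatorname{Ric}'(v)\|,$$
where the last norm has weight $r^{-7/2}$.

For $Z\in\mathcal V$ with linear part $A$, put $\phi_Z=\mathrm{id}+Z+\zeta(e^A-1-A)x$, where $\zeta$ vanishes on $B_1$ and equals $1$ near infinity. The map $Z\mapsto L(\phi_Z^*g_0-g_1)$ is $O(\delta)$ at $0$, and its derivative is $2\,\mathrm{id}+O(\delta+\|Z\|)$. So it has a zero of size $O(\delta)$.

For this zero, $v=\phi_Z^*g_0-g_1$ satisfies
$$\|v\|\lesssim\|\operatorname{Ric}'(v)\|\lesssim N+\delta\|v\|.$$
Hence $\|v\|\lesssim N$. Along $g_1+sv$, the Ricci tensor is $O(Nr^{-7/2})$ on the support of $v$. The first variation of $E$ now gives the result. ∎

## 6. The evolution of a bubble

We prove Theorem D by induction on $|\Gamma|$. In §§6–7 we assume it for all nontrivial groups of smaller order. For $|\Gamma|=2$ this assumption is vacuous.

**Proposition 6.1.** *If (a) holds, then so do (b) and (c).*

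*Proof.* Fix a compact interval $J\subset I$. We mostly omit the index $i$. Let $\varepsilon$ be ten times the supremum of $\varepsilon_i$ over a slightly larger interval. By (3.5) and Lemma 3.1, at each time in $J$ the neck $\varepsilon\le r\le r_0$ has a chart with
$$|g-g_e|\lesssim\delta\big((\varepsilon/r)^{3/2}+(r/r_0)^{1/2}\big).\tag{6.1}$$

**Step 1: the tree.** Take any $t_i\in J$. Lemma 4.3 gives a limit $Y$ at scale $\varepsilon$. It is non-flat, by (a) and (4.1). By Bishop–Gromov, the groups at its finitely many singular points have order less than $|\Gamma|$.

Apply the induction hypothesis to the rescaled flows at each of these points, and repeat. This produces a finite tree. By (a) for the smaller groups, the edge from $v$ to $c$ is a neck over $[Cs_c,s_v/C]\times[t_i-s_v^2,t_i+s_v^2]$. By (3.5) and Lemma 3.1, we have convergence to the tree as in §2, with $\alpha=\frac12$. This proves (b).

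Put $a=K\varepsilon$, where $K$ is a large constant chosen in Step 3. Until then, constants are independent of $K$, and $i$ is large depending on $K$. Let
$$e(t)=\int_{\Omega_a}|\operatorname{Ric}|^2 .$$
Let $\Omega^*$ be the time-independent region bounded by the image of a small coordinate sphere about $p$. Its boundary is convex, with mean curvature $H_\partial>0$.

Every sequence of times has a subsequence with a tree limit. So the following statements hold uniformly on $J$.

- We have $|\Omega_a|\lesssim a^4$.
- Divide $\Omega_a$ into cores and dyadic annuli, each of size $\rho$. The sum of $\rho^2\sup|\operatorname{Ric}|$ over the pieces tends to zero. Indeed, it tends to zero on every fixed core, and the terms decay geometrically into the necks.
- Consequently $e\to0$. By (6.1), $\|\operatorname{Ric}\|_{L^2(\Omega^*)}$ is as small as we wish when $\Omega^*$ is small.
- The Sobolev inequality $\|v\|_{L^4}^2\lesssim\int_{\Omega^*}|\nabla v|^2+\int_{\partial\Omega^*}H_\partial v^2$ holds, with a constant independent of the size of $\Omega^*$. To see this, patch the inequalities on the vertices and on a Euclidean ball, using logarithmic cutoffs in the necks. Their gradients are small in $L^4$.

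**Step 2: Ricci curvature in the outer neck.** Fix a time cutoff $\chi$ supported in the interior of $J$, and take $\ell=r_0$ in the norms of §3. Put
$$\mathcal M^2=\varepsilon^{-4}\int\chi^2e\,dt,\qquad w_1=(\varepsilon/r)^{1/2}+(r/r_0)^{1/2}.$$
Apply Lemma 3.2 to $\chi\nabla\operatorname{Ric}$ with the weight (3.2), as in the proof of (3.3). Using (6.1), we get
$$\rho\|\nabla\operatorname{Ric}\|_\rho\le C\big(\mathcal M(\varepsilon/\rho)^{5/2}+w_1(\rho)\big)+C'\delta\sum_{r\ \rm dyadic}\min\Big\{\Big(\frac r\rho\Big)^{3-\eta},\Big(\frac\rho r\Big)^{1-\eta}\Big\}w_1(r)\|\operatorname{Ric}\|_r ,$$
where $C'$ depends only on $\Gamma$ and $\eta$.

Let $Z$ be the least constant such that $\|\operatorname{Ric}\|_r\le Z(\mathcal M(\varepsilon/r)^{5/2}+1)$ on the neck. The sum above is $\lesssim Z(\mathcal M(\varepsilon/\rho)^{5/2}+w_1(\rho))$. The Poincaré inequality on consecutive annuli gives
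$$\|\operatorname{Ric}\|_\rho\le C+C'\sum_{r\ge\rho}r\|\nabla\operatorname{Ric}\|_r .$$
Hence $Z\le C+C'\delta Z$, and $Z$ is bounded. Therefore
$$\rho\|\nabla\operatorname{Ric}\|_\rho\lesssim\mathcal M(\varepsilon/\rho)^{5/2}+w_1(\rho).\tag{6.2}$$

Including scaled derivatives in $|\nabla\operatorname{Ric}|$, define
$$N(t)=\min\Big\{(100a)^{-2},\ r_0^{-2}+\delta^{-1}\sup_{a/10\le r\le r_0}\frac{r|\nabla\operatorname{Ric}|}{(a/r)^{1/4}+(r/r_0)^{1/4}}\Big\}.$$
Lemma 5.1 applies at time $t$ with $b=N(t)^{-1/2}$. It gives a complete ALE metric $\tilde g_t$ equal to $g_t$ on $\Omega_{a/2}$. Also $|\operatorname{Ric}(g_t)|\lesssim N(t)$ for $a/10\le r\le r_0$.

Let $\bar N(t)$ be the supremum of $N$ over $[t-3a^2,t+3a^2]$. By interior estimates and (3.1), the bound (6.2) also holds for suprema over parabolic boxes of size $\rho$. Summing over dyadic $\rho\ge a/10$ gives
$$\int\chi^2\bar N^2\,dt\lesssim K^{-5}\mathcal M^2+1.\tag{6.3}$$

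**Step 3: the energy bound.** Let $\varphi=\varphi_0(r/a)$ be a cutoff equal to $1$ on $\Omega_{a/3}$ and supported in $\Omega_{0.45a}$. For $0\le t'-t\le2a^2$, consider the path
$$\tilde g_t+\varphi(\cdot,t)(g_s-g_t),\qquad s\in[t,t'].$$
On the transition annulus, its velocity and its Ricci tensor are $O(\bar N)$. Lemma 5.2 compares its endpoint with $\tilde g_{t'}$. The first variation of $E$ therefore gives
$$E(\tilde g_{t'})-E(\tilde g_t)=\int_t^{t'}\!\!\int_{\Omega_a}\big(2|\operatorname{Ric}|^2-R^2\big)+O(a^6\bar N^2).\tag{6.4}$$

To remove the term $-R^2$, solve $-\Delta f=\varphi R$ on $\Omega^*$ at each time, with $f=0$ on the boundary. Set
$$P(t)=\int|\nabla f|^2=\max_{\hat f}\int\big(2\varphi R\hat f-|\nabla\hat f|^2\big).$$
We need three estimates for $f$.

- The Sobolev inequality bounds the Dirichlet heat kernel by $Cs^{-2}$. So $\|\Delta^{-1}F\|_{L^\infty}\lesssim\|F\|_{L^\infty}|\operatorname{supp}F|^{1/2}$. Summing over the pieces of Step 1 shows that $\|f\|_{L^\infty}\to0$.
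- The Sobolev inequality also gives $\|f\|_{L^4}+P^{1/2}\lesssim a\|\varphi R\|_{L^2}$.
- Reilly's formula, the Sobolev inequality for $|\nabla f|$, and the smallness of $\|\operatorname{Ric}\|_{L^2(\Omega^*)}$ give $\|\nabla f\|_{L^4}\lesssim\|\varphi R\|_{L^2}$.

Differentiating the maximum, we obtain
$$P'=\int\Big(2f\,\partial_t(\varphi R)-2\varphi R^2f-2\operatorname{Ric}(\nabla f,\nabla f)+R|\nabla f|^2\Big).$$
Here $\partial_t(\varphi R)=\Delta(\varphi R)+2\varphi|\operatorname{Ric}|^2+O(N/a^2)$, with the error supported on the transition annulus. The Laplacian contributes $-2\int\varphi^2R^2$. The three estimates for $f$ then give
$$P'\le-\int\varphi^2R^2+o(1)\,e+Ca^4N^2 .$$

Put $\mathcal E(t)=E(\tilde g_t)-P(t)$. By (6.4) and (2.1),
$$\mathcal E(t')-\mathcal E(t)\ge\int_t^{t'}e-Ca^6\bar N^2,\qquad|\mathcal E|\lesssim a^2e^{1/2}+a^4N .$$
In each interval $[ja^2,(j+1)a^2]$, choose a time $\tau_j$ at which $e$ is at most its mean over that interval. Multiply the inequality for $[\tau_j,\tau_{j+1}]$ by $\chi(\tau_j)^2$, and sum by parts. By (3.1) and Cauchy–Schwarz,
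$$\int\chi^2e\lesssim a^2\Big(\int\chi^2e\Big)^{1/2}+a^4\Big(1+\int\chi^2\bar N^2\Big).$$
With (6.3), this yields $\mathcal M^2\lesssim K^{-1}\mathcal M^2+K^4$. We now fix $K$ large. Then $\mathcal M$ is bounded.

It follows that $m=1+\varepsilon^{-4}e+N^2$ is bounded in $L^1(J')$, for any compact interval $J'$ in the interior of $J$. Let $m^*$ be the larger of $m$ and its Hardy–Littlewood maximal function on $J'$. By the weak $(1,1)$ inequality, $(m^*)^{1/2}$ is bounded in $L^{3/2}(J')$.

**Step 4: the velocity at good times.** The hypersurface $\Sigma_r$ is critical for $\frac r3|\Sigma|-|\Omega|$. Hence $\partial_tV_r=F_r(\operatorname{Ric})$, where $\nu$ is now the unit normal and
$$F_r(k)=\frac r3\int_{\Sigma_r}\big(k(\nu,\nu)-\operatorname{tr}k\big)+\int_{\Omega_r}\operatorname{tr}k .$$
For $A\ge10K$, put $v_A(t)=\varepsilon^{-4}V_{A\varepsilon}(t)$. Then $|v_A'|\le C_Am^{1/2}$.

*Claim. Let $t_i$ converge to an interior point $t$ of $J'$, with $m^*(t_i)\to\mu^2<\infty$. Let $(Y,\gamma)$ be the limit at scale $\varepsilon$. Then*
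$$\limsup\Big|v_A'(t_i)+\tfrac23R_oV(Y)\Big|\le\tfrac23C_\Gamma|W_o|\,V(Y)+C\mu A^{-1/4}.\tag{6.5}$$
*Here $R_o$ and $W_o$ are evaluated at $(p,t)$, and $C$ is independent of $A$, $\mu$ and $(t_i)$.*

We pass to subsequences freely.

*Applying the tree inequality.* The mean of $e$ over every short interval ending at $t_i$ is $\lesssim\mu^2\varepsilon^4$. Interior estimates give $s_v^2|\operatorname{Ric}|\lesssim\mu\varepsilon^2$ on the cores. Estimate (3.4) gives $r^2|\operatorname{Ric}|\lesssim\mu\varepsilon^2w_c$ on the joining annuli. Lemma 5.1 gives the bounds on the root end, with $\beta=\frac32$. So the tree inequality applies with $M_i=\varepsilon^2$, and
$$E(\varepsilon^{-2}\tilde g_{t_i})=o(\varepsilon^2).\tag{6.6}$$

From now on, use $\varepsilon$ as the unit of length. On $Y_{\rm reg}$ we have limits
$$k=\lim\varepsilon^{-2}\operatorname{Ric}(g),\qquad H=\lim\varepsilon^{-2}(\tilde g-g),\qquad\tilde k=\lim\varepsilon^{-2}\operatorname{Ric}(\tilde g)=k+\operatorname{Ric}'_\gamma(H).$$
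Both $k$ and $\tilde k$ satisfy the contracted Bianchi identity. At infinity, $|\tilde k|\lesssim\mu r^{-7/2}$. At distance $d$ from an orbifold point, $H=0$ and $k=O(d^{-3/2})$.

Pass to the limit in (2.1), using (6.6). The necks and vertices at scales below $d$ contribute $O(d^2)$, so nothing is lost at the orbifold points. The field $\zeta x$ differs from $\frac12\nabla u$ by $O(r^{-1/2})$. The Bianchi identity therefore lets us replace $\zeta x$ by $\frac12\nabla u$. Since $\mathbf o$ is trace-free, we obtain
$$\int_Y\langle\tilde k,\mathbf o\rangle=0.\tag{6.7}$$

*The trace of $k$ is constant.* The unscaled scalar curvatures $R(\cdot,t_i+\varepsilon^2s)$ converge to an ancient solution $y$ of the heat equation on $Y_{\rm reg}$, with $y(0)=\operatorname{tr}k$. The means of $\int_{\Omega_K}y^2+\sup_{r\ge K}y^2$ over $[-S,0]$ are bounded independently of $S$.

Points have zero $W^{2,2}$-capacity in dimension four, so $y$ extends across the orbifold points. The parabolic mean value inequality shows that $y$ is bounded. A bounded ancient solution on a complete Ricci-flat orbifold is constant.

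*The asymptotics of $H$.* Property 1 of Lemma 5.1 bounds $\partial^3h$ by a function that is integrable along the whole neck. So there is a single homogeneous quadratic tensor $H_2$, with coefficients $O(\mu)$, that describes $h$ at both ends of the neck:

- At the bubble scale, $H=H_2+O(\mu r^{7/4})$.
- At the original scale, $h$ converges to a tensor $h_\infty=H_2+O(r^{9/4})$.

By property 2 of the same lemma, $g_o+h_\infty$ is flat. Letting $r\to0$ shows that the linearized curvature of $H_2$ is $-\operatorname{Rm}_o(p,t)$, up to an orthogonal transformation.

Quadratic symmetric tensors, modulo $\mathcal S$ of cubic vector fields, are isomorphic to algebraic curvature tensors. Hence there is an equivariant decomposition
$$H_2=q_2g_e+\mathcal SZ_3+H_W,$$
where $q_2$ is quadratic, $Z_3$ is cubic, and
$$\Delta q_2=\tfrac13R_o,\qquad\operatorname{Ric}'_{g_e}(H_W)=0,\qquad|H_W|\le C|W_o|r^2 .$$

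There is a function $q$ on $Y$ with $\Delta q=\frac13R_o$ and $q=q_2+O(\mu r^{7/4})$. To construct it with uniform bounds, solve on the end by perturbation from the Euclidean Laplacian, and then correct by a Green potential. Put
$$H'=H-q\gamma-\mathcal S(\zeta Z_3),\qquad k_0=k-\nabla^2q-\tfrac16R_o\gamma .$$
Since $\operatorname{Ric}'(q\gamma)=-\nabla^2q-\frac12(\Delta q)\gamma$, we have
$$\tilde k=k_0+\operatorname{Ric}'(H'),\qquad H'=H_W+O(\mu r^{7/4}),\qquad k_0=O(\mu r^{-1/4}).$$
The trace of $k_0$ is constant and tends to zero, so it vanishes. By the Bianchi identity, $k_0$ is also divergence-free.

*Computing the velocity.* We have $v_A'(t_i)\to F_A(k)$. The divergence theorem and Lemma 4.2 give
$$F_A(\nabla^2q)=0,\qquad F_A(\gamma)=-4V(Y)+O(A^{-4}).$$
Since $\nabla u=2A\nu+O(A^{-3})$ on $\Sigma_A$, they also give
$$F_A(k_0)=\frac16\int_{\Omega_A}\langle k_0,\mathbf o\rangle+O(\mu A^{-1/4}).$$
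By (6.7), the last integral equals $-\int_{\Omega_A}\langle\operatorname{Ric}'(H'),\mathbf o\rangle+O(\mu A^{-7/2})$.

The trace-free tensor $\mathbf o=\nabla^2u-2\gamma$ lies in the kernel of the linearized Einstein operator, which is formally self-adjoint. So $\int_{\Omega_A}\langle\operatorname{Ric}'(H'),\mathbf o\rangle$ is a boundary term, bounded by
$$C\int_{\Sigma_A}\big(|H'||\nabla\mathbf o|+|\nabla H'||\mathbf o|\big).$$
Lemma 4.2 and (4.1) give $|\mathbf o|\lesssim V(Y)r^{-4}$, with a constant that depends only on $\Gamma$ and our fixed $\delta$. This proves (6.5).

**Step 5: integration.** By the Claim, on compact subintervals of the interior of $J'$,
$$\Big|v_A'+\tfrac23R_ov_A\Big|\le\tfrac23C_\Gamma|W_o|\,v_A+CA^{-1/4}(m^*)^{1/2}+z_i .$$
Here $0\le z_i\le C_A(m^*)^{1/2}$, and $z_i\to0$ uniformly on each set $\{m^*\le\mu^2\}$. The $L^{3/2}$ bound therefore gives $z_i\to0$ in $L^1$.

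By (a) and (4.1), $v_A$ has a positive lower bound for large $A$. Divide by $v_A$ and integrate. Let $i\to\infty$, and then $A\to\infty$. This proves (c). ∎

Combining (c) with (4.1) gives the following. If (a) holds, then for large $i$, uniformly for $t<t'$ in a compact interval,
$$\Big|\log\frac{\varepsilon_i(t')}{\varepsilon_i(t)}+\frac16\int_t^{t'}R_o\Big|\le\log\Lambda+\frac{C_\Gamma}6\int_t^{t'}|W_o| .\tag{6.8}$$
In particular, if $g_o$ is flat, then $\varepsilon_i$ varies by at most the factor $\Lambda$.

## 7. Control of the scale

It remains to prove (a). It suffices to do so along a subsequence of any given subsequence.

**Lemma 7.1.** *Let $J\subset I$ be a compact interval, and put $\bar\varepsilon_i=\sup_J\varepsilon_i$. Suppose that $\varepsilon_i(t_i)\gtrsim\bar\varepsilon_i$ for times $t_i$ converging to an interior point $t_0$ of $J$. Then $\varepsilon_i\gtrsim\bar\varepsilon_i$ on each compact subset of the interior of $J$.*

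*Proof.* Omit $i$, and put $d(t)=\operatorname{dist}(t,\partial J)$. Let $S(t)\le d(t)/2$ be maximal such that
$$(2\Lambda)^{-1}\le\varepsilon(t')/\varepsilon(t)\le2\Lambda\quad\text{for }|t'-t|<S(t).$$
We claim that
$$Q(t)=\Big(\frac{\varepsilon(t)}{\bar\varepsilon}\Big)^{\kappa}\frac{d(t)^2}{S(t)+\varepsilon(t)^2}$$
is bounded independently of $i$.

Suppose not, and choose $t_*$ with $Q(t_*)\ge\frac12\sup Q\to\infty$. Mark values at $t_*$ by a star, and put $\sigma^2=S_*+\varepsilon_*^2$. Then $\sigma=o(d_*)$. For $|t-t_*|\le d_*/2$,
$$S(t)+\varepsilon(t)^2\ge\tfrac18\sigma^2\big(\varepsilon(t)/\varepsilon_*\big)^\kappa.\tag{7.1}$$
If $\varepsilon(t)>2\Lambda\varepsilon_*$, then $S(t)\le|t-t_*|$. Since $\kappa>2$, it follows that
$$\varepsilon(t)\lesssim\varepsilon_*\big(1+|t-t_*|/\sigma^2\big)^{1/\kappa}\quad\text{for }|t-t_*|\le d_*/2.\tag{7.2}$$

*Case 1: $\sigma/\varepsilon_*$ is bounded.* By (7.2), Lemma 4.3 applies at scale $\varepsilon_*$. By (4.1), $\varepsilon(t)/\varepsilon_*$ eventually lies in $[\Lambda^{-1},\Lambda]$ on every bounded interval of rescaled time. So $S_*/\varepsilon_*^2\to\infty$, a contradiction.

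*Case 2: $\sigma/\varepsilon_*\to\infty$.* Then $S_*/\sigma^2\to1$. By (7.2) and (3.5), the flows at scale $\sigma$ converge to the flat cone away from its tip.

By (7.1), $S(t)\ge c\sigma^2$ for $|t-t_*|<S_*$. So $\varepsilon(t)$ is within a factor $(2\Lambda)^2$ of $\varepsilon_*$ on the longer interval $|t-t_*|<(1+c/2)\sigma^2$. On that interval the rescaled flows satisfy (a). Now (6.8) gives $S_*\ge(1+c/4)\sigma^2$, a contradiction.

So $Q$ is bounded. Thus $S(t)$ has a positive lower bound wherever $\varepsilon(t)/\bar\varepsilon$ and $d(t)$ do.

Let $J_0$ be the maximal open interval about $t_0$ on whose compact subsets $\varepsilon_i\gtrsim\bar\varepsilon_i$. The bound on $S$ shows that it is nonempty. By (6.8), on each compact subset of $J_0$ we have $\varepsilon_i\ge c\bar\varepsilon_i$ for large $i$, with $c$ independent of the subset. The bound on $S$ then extends $J_0$ past any endpoint interior to $J$. Hence $J_0$ is the interior of $J$. ∎

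*Proof of Theorem D(a).* Let $J=[t_1,t_2]$, and put $J_s=[t_1-s,t_2+s]$. Choose $s_0>0$ with $J_{4s_0}\subset I$. Define
$$\bar\varepsilon(s)=\sup_{J_s}\varepsilon,\qquad l(s)=\sup\{l\le s_0:\ \bar\varepsilon(s+l)\le2\Lambda\bar\varepsilon(s)\}\quad(0\le s\le3s_0).$$
If $\sup l$ stays away from zero along a subsequence, Lemma 7.1 applies on an interval containing $J$ in its interior, and we are done. So suppose that $\sup l\to0$.

Start at a continuity point of $\bar\varepsilon$ near $\frac32s_0$, where $l>0$. Whenever there is an $s'$ with $|s'-s|\le\sqrt{l(s)}$ and $l(s')>2l(s)$, move to $s'$. This process stops, and the total displacement is $O(\sup\sqrt l)$. We reach a point $s\in[s_0,2s_0]$ such that, with $l=l(s)$,
$$\bar\varepsilon(s'+3l)>2\Lambda\,\bar\varepsilon(s')\quad\text{for }|s'-s|\le\sqrt l.\tag{7.3}$$
Iterating (7.3) gives $\bar\varepsilon(s+\sqrt l/2)\le2^{-c/\sqrt l}=o(\sqrt l)$. By (3.5), the flows at scale $\sqrt l$ about any times in $J_s$ converge to the flat cone away from its tip.

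Choose $t_*\in J_s$ with $\varepsilon(t_*)\ge\frac34\bar\varepsilon(s)$. By (7.3), $t_*\notin J_{s-3l}$. So $t_*$ is within $3l$ of an endpoint of $J_s$, say the right one. The other case is identical.

On $[t_2+s-5l,\ t_2+s+l/2]$ we have $\varepsilon\le2\Lambda\bar\varepsilon(s)$. Apply Lemma 7.1 and (6.8) to the rescaled flows on this interval. They give
$$\varepsilon(t_2+s-4l)\ge\frac{3}{4\Lambda}\,\bar\varepsilon(s)>\bar\varepsilon(s-3l).$$
But $t_2+s-4l\in J_{s-3l}$. This contradiction proves (a), and completes the induction. ∎

## 8. Proofs of Theorems A, B and C

Fix a point of the singular time slice. Let $\mathcal X_\tau$ be the flow rescaled about it by $\tau^{-1}$, with its conjugate heat kernel. Let $d_{\mathbb F}$ metrize $\mathbb F$-convergence on compact time intervals.

**Lemma 8.1.** *Let $X$ be a tangent flow at this point. Let $\Pi$ be a nonempty finite set of its orbifold points, invariant under the isometries preserving the potential. Suppose that $R+C_\Gamma|W|<3$ at each point of $\Pi$.*

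*Then, for every small $\rho>0$, there is a tangent flow $X_\rho$ at the same point with $d_{\mathbb F}(X_\rho,X)=\rho$. In $X_\rho$, the necks around $\Pi$ continue down to radius zero, and so end at orbifold points with the same groups.*

*Proof.* If $\mathcal X_\tau$ is close to $X$, its time $-1$ slice contains necks corresponding to $\Pi$. The invariance of $\Pi$ makes this collection of necks independent of the approximation used. Let $\hat\varepsilon(\tau)$ be the largest of their inner radii.

On $X$, the curvature at an orbifold point is proportional to $|t|^{-1}$. By (6.8), along any sequence of flows converging to $X$, for each fixed $\lambda>1$ and large $i$,
$$\frac{\varepsilon_i(-\lambda)}{\sqrt\lambda}\le\Lambda\,\lambda^{(R+C_\Gamma|W|-3)/6}\,\varepsilon_i(-1).$$
Fix $\lambda$ so that the factor on the right is less than $\frac12$ at every point of $\Pi$. Arguing by contradiction, we find $\rho_0,\tau_0>0$ such that
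$$\tau\le\tau_0,\quad d_{\mathbb F}(\mathcal X_\tau,X)\le\rho_0\quad\Longrightarrow\quad\hat\varepsilon(\lambda\tau)\le\tfrac12\hat\varepsilon(\tau).\tag{8.1}$$

Let $\rho\le\rho_0$, and choose $\tau_i\to0$ with $\mathcal X_{\tau_i}\to X$. Let $\sigma_i$ be the first of the scales $\lambda^k\tau_i$ that exceeds $\tau_0$, or at which the distance to $X$ exceeds $\rho$. By (8.1),
$$\hat\varepsilon(\sigma_i)\le\hat\varepsilon(\tau_i)\to0 .$$
On a compact time interval before $T$, the radii of $\delta$-spheres are bounded below. Hence $\sigma_i\to0$.

A subsequence of $\mathcal X_{\sigma_i}$ therefore converges to a tangent flow $X_\rho$, in which the necks continue to radius zero. By self-similarity, $\mathcal X_{\sigma_i/\lambda}$ has the same limit. So $d_{\mathbb F}(X_\rho,X)=\rho$. ∎

**Proof of Theorem A.** Suppose that $X=\mathbb R^4/\Gamma$ is a tangent flow, and apply Lemma 8.1 to its tip. The shrinker $X_\rho$ has entropy $-\log|\Gamma|$, and it has an orbifold point $p'$ with group $\Gamma$.

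By (B3), the Nash entropy based at $(p',-1)$ tends to $-\log|\Gamma|$ both as $\tau\to0$ and as $\tau\to\infty$. It is therefore constant. So the flow before time $-1$ is self-similar about $(p',-1)$, and it equals its tangent flow there. Thus $X_\rho=\mathbb R^4/\Gamma=X$. This contradicts $\rho>0$.

By (B1), every tangent flow at a singular point now has $R>0$. Let $\nu_t$ be the conjugate heat kernel measure based at such a point. Any sequence $t_i\to T$ has a subsequence along which $\mathcal X_{T-t_i}$ converges to a tangent flow. Smooth convergence on the regular part, together with $R\ge-C$, gives
$$\liminf_{t\to T}\,(T-t)\int_MR\,d\nu_t>0 .$$
This proves the stated bound, in a form localized at every singular point. ∎

**Proof of Theorem B.** Suppose that an orbifold point of a tangent flow has $R+C_\Gamma|W|<3$. Its orbit under the isometries preserving the potential is finite, because the weighted volume is finite. Lemma 8.1 then shows that the tangent flow is not unique. On $S^3\times\mathbb R$ we have $R=\frac32$ and $W=0$, so this applies to its singular quotients.

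Now let $X=S^4/G$ have singular points. Here $R=2$ and $W=0$. Apply Lemma 8.1 to the set $\Pi$ of all singular points. As $\rho\to0$, the compact orbifolds $X_\rho$ converge smoothly to $X$ away from $\Pi$.

Near $\Pi$, estimate (3.5) with $a\to0$ gives $|\operatorname{Rm}|\lesssim r^{-1-\eta}$. So the curvature is uniformly bounded in $L^3$, and the Sobolev constants are uniform by Lemma 3.1. Moser iteration for the shrinker equation $\Delta_f\operatorname{Rm}=\operatorname{Rm}+\operatorname{Rm}*\operatorname{Rm}$ bounds the curvature on the local covers. Hence the convergence is smooth in orbifold charts.

For small $\rho$, the shrinker $X_\rho$ thus has positive curvature operator. Hamilton's pinching estimate [Ham] holds on compact orbifolds by the maximum principle, and it forces $X_\rho$ to be round. Only finitely many round orbifolds have volume above a given positive bound. So $X_\rho=X$ for small $\rho$, a contradiction. ∎

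**Proof of Theorem C.** Now let $\mathcal X_\tau$ denote the blow-downs of the ancient flow, and let $X=\mathbb R^4/\Gamma$. The implication (8.1) holds for large $\tau$, with the same proof.

Suppose that the blow-downs leave a small neighborhood of $X$ at arbitrarily large scales. The first-exit argument of Lemma 8.1 then produces a tangent flow $X_\rho$ at infinity, and the entropy argument of Theorem A excludes it. Hence $\mathcal X_\tau\to X$ as $\tau\to\infty$.

The neck and its inner radius $\varepsilon(t)$ are therefore defined for all $t\ll0$. By Theorem D(b), the neck bounds a compact region, and $\varepsilon(t)^{-2}g_t$ subconverges to non-flat Ricci-flat ALE orbifolds. For every $\lambda$, (6.8) gives $\varepsilon(t')\le\Lambda\varepsilon(t)$ for $\lambda t\le t'\le t$, once $|t|$ is large. Thus $\varepsilon(t)\lesssim|t|^\theta$ for every $\theta>0$.

Fix a large constant $A$. For large $r$, convergence to the cone provides the sphere $\Sigma_{r,t}$ whenever $t\le-r^2/A^2$ and $\varepsilon(t)<r$. Pseudolocality [CTY] and Shi's estimates continue it as a $\delta$-sphere up to time $0$. So the flow has a neck over
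$$\{r\ge C_\theta(1+|t|)^\theta,\ t\le0\}.$$

At a fixed time, apply (3.5) for large $r$, with $b=r^3$ and $a=Cb^{2\theta}$. This gives
$$r^2|\operatorname{Rm}|\lesssim r^{-(2-\eta)(1-6\theta)}+r^{-2+2\eta}.$$
Both $\eta$ and $\theta$ can be taken arbitrarily small. By Lemma 3.1, $g_t$ is ALE of every order $\beta<2$. In particular, the hypothesis $\beta>\frac43$ of [LO, Theorem 1.3] holds. In the spin case that theorem gives a parallel spinor, so the flow is static and hyperkähler. ∎
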